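# The low-agreement Polishchuk–Spielman theorem over prime fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assign a polynomial of degree at most $d$ to each row and each column of an $n\times n$ grid, and suppose that the two assignments agree on an $\varepsilon$ fraction of the grid. Chiesa, Manohar and Shinkar showed that the agreement is explained by bivariate polynomials when $n$ is exponential in $d$, and left open how far $n$ can be reduced. Over prime fields and in characteristic zero, we show that the threshold is $n=\Theta(d/\varepsilon^2)$. The same method gives proximity gaps for Reed–Solomon codes of large characteristic up to the Johnson radius, with arbitrarily small loss and a number of exceptions independent of the block length. We start from de Zeeuw's proof of Rudnev's point–plane incidence bound, which contains the case $d=1$.

## 1. Introduction

Throughout, $\mathbb F$ is a field with algebraic closure $k$ and characteristic $p$. We put $p=\infty$ in characteristic zero.

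Let $X,Y\subset\mathbb F$ have sizes $n,m$, and let $d,e\ge1$. We are given a *row* $R_b\in\mathbb F[x]$ of degree at most $d$ for each $b\in Y$, and a *column* $C_a\in\mathbb F[y]$ of degree at most $e$ for each $a\in X$. An *agreement* is a pair $(a,b)$ with $R_b(a)=C_a(b)$.

A *$(d,e)$-polynomial* is a polynomial $P\in\mathbb F[x,y]$ with $\deg_xP\le d$ and $\deg_yP\le e$. It *contains* row $b$ if $P(x,b)=R_b(x)$, and column $a$ if $P(a,y)=C_a(y)$. It *explains* the agreement $(a,b)$ if it contains both.

### Previous results

Take $m=n$ and $e=d$.

- Polishchuk and Spielman [PS] proved that agreement close to $1$ is mostly explained by one polynomial, already for $n=O(d)$. This is the basis of their nearly linear size PCPs.
- Chiesa, Manohar and Shinkar [CMS] proved an analogue for small agreement $\varepsilon$, with field size exponential in $d$, and left open the problem of reducing it.
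- Harsha, Kumar, Saptharishi and Sudan [HKSS] reached linear field size for the line–point test, using lines in all directions.
- The recent paper [LP] proves a high-degree version of the two-direction Polishchuk–Spielman lemma by Hensel lifting. It uses this to analyse tests with few lines at small agreement, for fields of size at least $d^2/\mathrm{poly}(\varepsilon)$. It also exhibits obstructions over smaller fields.

Thus the best previous bounds of this kind that I know of are quadratic in $d$. Over general fields, quadratic size is necessary (Example 9).

### New results

Over prime fields the quadratic barrier disappears.

**Theorem 1.** *There is an absolute constant $c_0$ with the following property. Let $0<\varepsilon\le1$ and suppose that*
$$n\ge c_0d/\varepsilon^2,\qquad m\ge c_0e/\varepsilon^2,\qquad p\ge c_0d/\varepsilon^2 .$$
*Then there is a list of at most $128/\varepsilon$ $(d,e)$-polynomials that explains all but at most $\varepsilon nm$ agreements.*

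*If there are at least $2\varepsilon nm$ agreements, then some $(d,e)$-polynomial explains at least $\varepsilon^2nm/128$ of them, and some $(d,e)$-polynomial contains at least $\varepsilon m/5$ rows.*

Over $\mathbb F_p$ the third hypothesis follows from the first. Proposition 8 shows that the size $d/\varepsilon^2$ is optimal up to a constant, simultaneously in $d$ and $\varepsilon$. This settles the problem of [CMS] for prime fields and in characteristic zero.

Our second result concerns proximity gaps. For words $u_0,\dots,u_e:X\to\mathbb F$, write $u^{(b)}=\sum_i b^iu_i$. One asks how many of the words $u^{(b)}$ can be close to the Reed–Solomon code when the $u_i$ are not jointly close to it. Fix $\rho=d/n$ and $e=1$. The following bounds on the number of these exceptions are known.

- For agreement above $\rho^{1/3}$ it is $O(1)$, if an arbitrarily small loss in agreement is allowed [BGKS].
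- For agreement above the Johnson threshold $\rho^{1/2}$ it is $O(n)$, with no loss [BCHKS]. This improved the bound $O(n^2)$ of [BCIKS].
- In large characteristic, bounds polynomial in $n$ now hold up to capacity; see [Cap].

In characteristic two, no bound independent of $n$ holds throughout the Johnson range, even with loss [BGKS, BCHKS]. We prove such a bound in large characteristic, for every evaluation set.

**Theorem 2.** *Let $\rho=d/n<1$, $0<\eta\le1$ and $p>64n/\eta^2$, and let $u_0,\dots,u_e:X\to\mathbb F$ be arbitrary.*

*(a) There are at most $4/(\eta\sqrt\rho)$ $(d,e)$-polynomials $P_i$ such that, for all but at most $450e/(\rho\eta^3)$ values $b\in\mathbb F$, every polynomial of degree at most $d$ that agrees with $u^{(b)}$ on at least $(1+\eta)\sqrt\rho\,n$ points is one of the $P_i(x,b)$.*

*(b) Let $\alpha\ge(1+\eta)\sqrt\rho$ and $\zeta>0$. Suppose that for more than*
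$$\frac{450e}{\rho\eta^3}+\frac{4e}{\zeta\eta\sqrt\rho}$$
*values of $b$, the word $u^{(b)}$ agrees with some polynomial of degree at most $d$ on at least $\alpha n$ points. Then there is a set of at least $(\alpha-\zeta)n$ points on which every $u_i$ coincides with a polynomial of degree at most $d$.*

Both theorems rest on the following uniform specialization theorem.

**Theorem 3.** *Let $Q\in k[x,y,z]$ be irreducible, with degrees $D,h,r$ in $x,y,z$ respectively. Assume $r\ge1$ and $p>2r(D+1)$. Let $L$ be the function field of the surface $Q=0$. If $Q(x,b,z)$ has a root $z\in k(x)$ for more than $20rh$ values $b\in k$, then $L=E(x)$ for a finite extension $E$ of $k(y)$.*

The essential point is that the bound $20rh$ does not involve $D$ or the degrees of the roots.

### Method

De Zeeuw [dZ] proves Rudnev's bound [R] by sending a point $(v_1,v_2,v_3)$ and a plane $V_3=a+\sigma V_1+\tau V_2$ to the two lines
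$$\Big\{y=\frac{v_2}{v_1},\ z=\frac{v_3-x}{v_1}\Big\}\qquad\text{and}\qquad\{x=a,\ z=\sigma+\tau y\}. \tag{1}$$
These lines meet exactly when the point lies on the plane. He interpolates a surface through one family of lines and counts intersections with the other family on each component, following Guth and Katz [GK].

The lines in (1) are precisely a row and a column of degree one. We run the same argument on the space curves $\{y=b,\ z=R_b(x)\}$ and $\{x=a,\ z=C_a(y)\}$. The graphs $z=P(x,y)$ take the place of doubly ruled quadrics. Theorem 3 replaces the classical theory of ruled surfaces, which is specific to lines.

## 2. Proof of Theorem 3

We use adjunction, Riemann–Hurwitz and Stein factorization, together with three standard facts.

- **Minimal resolution** [B, Ch. 4]. A normal projective surface has a resolution, an isomorphism over its smooth locus, that contracts no $(-1)$-curve. Every other resolution factors through it.
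- **Hodge index theorem** [H, V.1.9]. On a smooth projective surface, if $F$ is not numerically trivial, $F^2=0$ and $Z\cdot F=0$, then $Z^2\le0$.
- **Abhyankar's lemma** [SGA1, XIII.5]. A normal domain that is finite of degree less than $p$ over $k[[x,u]]$, and étale away from $x=0$, has the form $k[[x^{1/j},u]]$.

We will show that the ramification divisor $\Gamma$ has large self-intersection compared with its intersection with the given roots. The Hodge index theorem will give the opposite inequality. The latter step is modelled on arguments of Szpiro and Zhang about points of small height.

If $r=1$, take $E=k(y)$. From now on assume $r\ge2$.

### Setup

Since $p>r$, the extension $L/k(x,y)$ is separable. Let $S_0$ be the normalization of $\mathbb P^1\times\mathbb P^1$ in $L$, let $S\to S_0$ be its minimal resolution, and let $f=(x,y):S\to\mathbb P^1\times\mathbb P^1$. Write $F$ and $H$ for the classes of the fibres of $x$ and $y$. They are nef, with $F^2=H^2=0$ and $F\cdot H=r$.

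Let $\Gamma$ be the divisor of the Jacobian determinant of $f$. It is effective, it contains every contracted curve, and
$$\Gamma\sim K_S+2F+2H.$$

Let $\Delta$ be the discriminant in $z$ of the trihomogenization of $Q$. It is a nonzero form of bidegree $((2r-2)D,(2r-2)h)$. We have $f_*\Gamma\le\operatorname{div}\Delta$. Indeed, at a codimension-one point of $\mathbb P^1\times\mathbb P^1$, a constant Möbius change of $z$ makes the leading coefficient of $Q$ a unit. Then $\Delta$ is, up to a unit, the discriminant of an order in $L$, while $f_*\Gamma$ is defined by the discriminant of the maximal order. Hence
$$v:=\Gamma\cdot F\le2rh,\qquad \Gamma\cdot H\le2rD<p. \tag{2}$$

Discard the at most $2rh$ values $b$ with $\Delta(x,b)\equiv0$. We retain distinct values $b_1,\dots,b_N$, where $N>18rh\ge9v$. None of the lines $y=b_j$ is contained in the branch divisor.

The given root at $b_j$ is simple, so it defines a curve $R_j\subset S$ that maps birationally, hence isomorphically, onto the line $y=b_j$. The curves $R_j$ are pairwise disjoint, and none is a component of $\Gamma$. They satisfy $R_j\cdot F=1$ and $R_j\cdot H=0$. Adjunction gives
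$$\Gamma\cdot R_j=-R_j^2. \tag{3}$$

### Step 1: $\Gamma$ is nef

Let $G\subset S$ be an irreducible curve. If $G^2\ge0$, then $\Gamma\cdot G\ge0$ because $\Gamma$ is effective.

If $G^2<0$, adjunction gives $K_S\cdot G\ge-1$, with equality only for a $(-1)$-curve. If $G$ is not contracted by $f$, then $(F+H)\cdot G\ge1$, so $\Gamma\cdot G\ge1$. If $G$ is contracted, then $\Gamma\cdot G=K_S\cdot G\ge0$ by minimality.

### Step 2: a lower bound for $\Gamma^2$

Call a component $G$ of $\Gamma$ *oblique* if both $x$ and $y$ are nonconstant on it. A *branch* is a point $c$ of the normalization $\widetilde G$ of an oblique component. Let $o(c)$ be the ramification index of $y:\widetilde G\to\mathbb P^1$ at $c$. Put $\iota(c)=1$ if the image of $c$ in $S$ lies on a contracted curve, and $\iota(c)=0$ otherwise. Define
$$w(c)=o(c)-1+\iota(c).$$
We claim that
$$\sum_c w(c)\le2\Gamma^2. \tag{4}$$

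Let $G$ be oblique, with multiplicity $\nu$ in $\Gamma$. By (2), the map $y:\widetilde G\to\mathbb P^1$ has degree $H\cdot G<p$, so it is separable. Adjunction and Riemann–Hurwitz give
$$G^2+K_S\cdot G\ge2g(\widetilde G)-2\ge-2H\cdot G+\sum_{c\in\widetilde G}(o(c)-1).$$
Thus $G^2+\Gamma\cdot G\ge\sum_{c\in\widetilde G}(o(c)-1)$.

The effective divisor $\Gamma-\nu G$ contains all contracted curves and does not contain $G$. Hence $\Gamma\cdot G\ge\nu G^2+\sum_{c\in\widetilde G}\iota(c)$. Combining these inequalities,
$$2\nu\,\Gamma\cdot G\ \ge\ (\nu+1)\,\Gamma\cdot G\ \ge\ \nu(\Gamma\cdot G+G^2)+\sum_{c\in\widetilde G}\iota(c)\ \ge\ \sum_{c\in\widetilde G}w(c).$$
Sum over the oblique components. The other components contribute nonnegatively to $\Gamma^2$ by Step 1. This proves (4).

### Step 3: a local estimate

**Claim.** *Let $R$ be one of the $R_j$, let $\sigma\in R\cap\Gamma$, and let $\sigma_0$ be the image of $\sigma$ in $S_0$. Then some branch $c$ with image $\sigma_0$ satisfies $(\Gamma\cdot R)_\sigma\le2w(c)$.*

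*Proof.* Change coordinates on the two factors so that $f(\sigma)=(0,0)$. Let $M$ be the largest value of $o(c)$ among branches with image $\sigma_0$, and put $M=0$ if there are none. We first show that
$$(\Gamma\cdot R)_\sigma\le M. \tag{5}$$

Put $u=y/x^M$, and let $S'$ be the normalization of $U=\operatorname{Spec}k[x,u]$ in $L$. The natural morphism $S'\to S_0$ is an open immersion on $\{x\ne0\}$. The strict transform $R'$ of $R$ maps isomorphically onto the line $u=0$. Let $\sigma'\in R'$ be the point above the origin. It maps to $\sigma_0$.

Suppose that a ramification curve of $S'\to U$ passes through $\sigma'$ and does not lie over $x=0$. It corresponds to a component $G$ of $\Gamma$ on which $x$ is nonconstant. The function $y$ is also nonconstant on $G$, because $y=0$ is not contained in the branch divisor. A place of $k(G)$ centred at $\sigma'$ is therefore a branch $c$ with image $\sigma_0$. It satisfies
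$$o(c)=M\operatorname{ord}_cx+\operatorname{ord}_cu\ge M+1,$$
which contradicts the choice of $M$.

The completed local ring of $S'$ at $\sigma'$ is thus a normal domain, finite of degree at most $r$ over $k[[x,u]]$, and unramified in codimension one away from $x=0$. Since $k[[x,u]][1/x]$ has dimension one, the extension is étale away from $x=0$. By Abhyankar's lemma the ring is $k[[x^{1/j},u]]$. As $x$ is a uniformizer on $R'$, we have $j=1$. So $S'$ is smooth at $\sigma'$, with local parameters $x,u$.

Compactify $S'$ over $S_0$ and resolve its singularities, leaving a neighbourhood of $\sigma'$ unchanged. The resulting resolution of $S_0$ factors through $S$. Hence $S'\dashrightarrow S$ is a morphism near $\sigma'$, and it identifies the germ $(R',\sigma')$ with $(R,\sigma)$. Since
$$dx\wedge dy=x^M\,dx\wedge du,$$
the chain rule shows that the pullback of a local equation of $\Gamma$ divides $x^M$. Restricting to $R'$ proves (5).

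In particular $M\ge1$, so there is a branch $c$ with image $\sigma_0$ and $o(c)=M$. There are two cases.

- If $\sigma_0$ is singular, its fibre in $S$ is a union of contracted curves. Then $\iota(c)=1$ and $w(c)=M$.
- If $\sigma_0$ is smooth, then $c$ maps to $\sigma$. Since $\sigma\in\Gamma$, the covectors $dx$ and $dy$ are dependent at $\sigma$. On $T_\sigma R$ the first is nonzero and the second is zero, so $dy$ vanishes at $\sigma$. Hence $M\ge2$ and $w(c)\ge M-1\ge M/2$.

In both cases the claim follows from (5). ∎

Distinct points of $\bigcup_jR_j$ have distinct images under $f$, so they receive distinct branches. By (4),
$$I:=\sum_j\Gamma\cdot R_j\le4\Gamma^2. \tag{6}$$

### Step 4: the Hodge index theorem

The divisor $Z=N\Gamma-v\sum_jR_j$ satisfies $Z\cdot F=0$. By (3), (6) and the disjointness of the $R_j$,
$$0\ \ge\ Z^2=N^2\Gamma^2-2NvI-v^2I\ \ge\ I\left(\frac{N^2}{4}-2Nv-v^2\right).$$
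The last factor is positive because $N>9v$. Therefore $I=0$, and so $R_1^2=0$.

Let $S\xrightarrow{t}T\to\mathbb P^1$ be the Stein factorization of $y$, and let $\Phi$ be the fibre of $t$ containing $R_1$. The curve $R_1$ has multiplicity one in $\Phi$, and $R_1\cdot(\Phi-R_1)=0$. Since $\Phi$ is connected, $\Phi=R_1$. Thus $\Phi\cdot F=1$, which says that $(x,t):S\to\mathbb P^1\times T$ has degree one. Hence $L=k(T)(x)$, and Theorem 3 is proved. ∎

## 3. Surfaces containing many rows and columns

A polynomial $Q(x,y,z)$ *contains* row $b$ if $Q(x,b,R_b(x))\equiv0$, and *contains* column $a$ if $Q(a,y,C_a(y))\equiv0$. The following observation is immediate from the degree of $Q(a,y,C_a(y))$.

**Observation 4.** *A column not contained in $Q$ has at most $\deg_yQ+e\deg_zQ$ agreements with the rows contained in $Q$.*

**Proposition 5.** *Let $Q$ be irreducible with degrees $D,h,r$ in $x,y,z$, where $r\ge1$ and $p>2r(D+1)$. Let $0<\theta\le1$. Suppose that $Q$ contains $N$ rows and $N'$ columns, with*
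$$N>20rh+8(h+e)/\theta,\qquad N'>(1+\theta)d.$$
*Then $Q$ is a constant multiple of $z-P(x,y)$ for a $(d,e)$-polynomial $P$.*

*Proof.* We combine Theorem 3 with the resultant argument of [PS].

By Theorem 3, $L=E(x)$, where $E$ is the function field of a smooth projective curve $T$. Write $z=A/B$ with $A,B\in E[x]$ coprime, and put $\beta=\deg_xB$.

Regard the coefficients of $A$ and $B$ as sections, with no common zero, of a line bundle $\mathcal L$ on $T$. Then $A$ and $B$ have no common zero on the curve $T_{k(x)}$: such a zero would give either a common zero of all the coefficients or a common factor in $E[x]$. So $\deg\mathcal L$ is the degree of the function $z$ on $T_{k(x)}$, which is $h$.

The local ring of the surface $Q=0$ along row $b$ is dominated by a valuation ring of $L$. This valuation is trivial on $k(x)$ and lies over $y=b$, so it is given by a point $t_b\in T$ above $b$. The residue of $z$ there is $R_b$. Thus
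$$A(x,t_b)=R_b(x)\,B(x,t_b). \tag{7}$$
Similarly, a valuation dominating column $a$ is trivial on $k(y)$, hence on $E$. It is therefore the $(x-a)$-adic valuation of $E(x)$, and
$$A(a)=C_a(y)\,B(a)\quad\text{in }E. \tag{8}$$

*The denominator has small degree.* By (7), the coefficients of $A$ in degrees above $\beta+d$ vanish at $N>h$ points of $T$. So $\deg_xA\le\beta+d$.

Consider the Sylvester map $(U,V)\mapsto UA+VB$, with $\deg U<\beta$ and $\deg V<\beta+d$, into the polynomials of degree less than $2\beta+d$. By coprimality, its determinant is a nonzero section of $\mathcal L^{2\beta+d}$. At $t_b$, equation (7) shows that the image lies in the space of multiples of $B(x,t_b)$ by polynomials of degree less than $\beta+d$. The corank there is at least $\beta$, so the determinant vanishes to order at least $\beta$. Hence
$$N\beta\le(2\beta+d)h.$$
Since $h\le\theta N/8$, this gives $\beta\le\theta d/6$. In particular $N'>d+2\beta$.

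*The surface has degree one in $z$.* Choose $d+2\beta+1$ of the columns. By linear algebra there are $A_0,B_0\in k(y)[x]$, not both zero and of degrees at most $\beta+d$ and $\beta$, with $A_0(a)=C_a(y)B_0(a)$ for these columns. Necessarily $B_0\ne0$. By (8), the polynomial $AB_0-A_0B$ has more than $d+2\beta$ roots, so it is zero. Thus $z\in k(x,y)$ and $r=1$.

*The denominator is constant.* We may now write $Q=Bz-A$ with $A,B\in k[x,y]$ coprime, $\deg_xB=\beta$ and $\deg_xA\le\beta+d$. Put $\beta'=\deg_yB\le h$. By (8) and $N'>\beta+d$, we have $\deg_yA\le\beta'+e$.

The Sylvester determinant above has degree in $y$ at most
$$\Lambda=\beta(\beta'+e)+\beta'(\beta+d).$$
So $N\beta\le\Lambda$. Interchanging $x$ and $y$ gives $N'\beta'\le\Lambda$. Therefore
$$\Lambda\le\Lambda\left(\frac{\beta'+e}{N}+\frac{\beta+d}{N'}\right).$$
The bracket is less than $\theta/8+(1+\theta/6)/(1+\theta)$, which is less than $1$. Hence $\Lambda=0$ and $\beta=\beta'=0$.

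So $P=A/B$ is a polynomial of the required degrees. Its coefficients lie in $\mathbb F$, by interpolation from $e+1$ of its rows. ∎

## 4. Proof of Theorem 1

The next lemma is de Zeeuw's bipartite count, combined with the degree reduction by random sampling of [GK].

**Lemma 6.** *Let $s\ge1$ be an integer with $n\ge32ds^2$ and $p>144ds^2$, and let $m$ be arbitrary. There are at most $8s$ $(d,e)$-polynomials and a set $Y'\subset Y$ with $|Y'|\le1408es^2$ such that the rows outside $Y'$ have at most $2nm/s+16esn$ unexplained agreements.*

*Proof.* Call a row *rich* if it has at least $n/s$ agreements. Choose a uniformly random set of $32ds^2$ columns. The number of chosen columns that agree with a given rich row is hypergeometric, with mean $\mu\ge32ds$ and variance at most $\mu$. By Chebyshev's inequality it exceeds $16ds$ with probability at least $1-1/(8s)$. Fix a choice for which it exceeds $16ds$ for all but at most $m/(8s)$ rich rows.

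There is a nonzero $Q$, of degrees at most $8sd,\ 8se,\ 8s$ in $x,y,z$, that contains all the chosen columns. Indeed, each column imposes at most $16se+1$ linear conditions, and
$$(8sd+1)(8se+1)(8s+1)>32ds^2(16se+1).$$
The polynomial $Q(x,b,R_b(x))$ has degree at most $16ds$. So $Q$ contains all but at most $m/(8s)$ rich rows. The rows not contained in $Q$ have at most $9nm/(8s)$ agreements in total.

Let $Q_i$ be the distinct irreducible factors of $Q$ over $k$, and put $h_i=\deg_yQ_i$ and $r_i=\deg_zQ_i$. Assign each row contained in $Q$ to one factor that contains it. Let $Y_i$ be the set of rows assigned to $Q_i$.

By Observation 4, the total number of agreements between a row of some $Y_i$ and a column not contained in $Q_i$ is at most
$$n\sum_i(h_i+er_i)\le16esn.$$
It remains to consider agreements between $Y_i\neq\emptyset$ and the columns contained in $Q_i$. There are three cases.

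1. *$Q_i$ contains at most $2d$ columns.* These factors contribute at most $2dm\le nm/(16s)$ agreements in total. This case includes $r_i=0$, since then $Q_i$ is a multiple of some $y-b$ and contains no column.
2. *$Q_i$ contains more than $2d$ columns, and $|Y_i|\le20r_ih_i+8(h_i+e)$.* Put $Y_i$ into $Y'$. There are at most $8s$ such factors, so $|Y'|\le1280es^2+128es$.
3. *Neither case applies.* Proposition 5 applies with $\theta=1$, because $16s(8sd+1)\le144ds^2<p$. So $Q_i$ is a multiple of $z-P_i$, and $P_i$ explains the agreements in question. There are at most $8s$ such factors.

Adding the contributions proves the lemma. ∎

*Proof of Theorem 1.* Let $s$ be a power of two with $4/\varepsilon\le s<8/\varepsilon$. For large $c_0$, the hypotheses of Lemma 6 hold for $s$ and for all smaller parameters.

Apply the lemma with parameter $s$. Apply it again to the remaining rows $Y'$ with parameter $s/2$, and continue down to parameter $1$. The application with parameter $s'<s$ receives at most $1408e(2s')^2$ rows, so it leaves $O(es'n)$ agreements unexplained. The rows that remain at the end have $O(en)$ agreements.

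In total we obtain $\ell\le16s<128/\varepsilon$ distinct polynomials. The number of unexplained agreements is at most
$$2nm/s+O(esn)\le\varepsilon nm/2+O(en/\varepsilon)\le\varepsilon nm,$$
provided $c_0$ is large.

Now suppose there are at least $2\varepsilon nm$ agreements. Then at least $\varepsilon nm$ are explained, so one polynomial explains at least $\varepsilon^2nm/128$.

Finally, let $X_i$ be the set of columns contained in the $i$-th polynomial. Two distinct $(d,e)$-polynomials share at most $d$ columns, so
$$\sum_i|X_i|\le n+\ell^2d/2\le5n.$$
Hence some polynomial contains at least $\varepsilon nm/(5n)=\varepsilon m/5$ rows. ∎

As a consequence, boundedly many directions suffice for the line–point test over prime fields of linear size.

**Corollary 7.** *Let $g:\mathbb F_p^2\to\mathbb F_p$, where $p\ge16c_0d/\varepsilon^4$, and fix any $s\ge2/\varepsilon$ directions. Suppose each line in these directions carries a polynomial of degree at most $d$, and these polynomials agree with $g$ on at least an $\varepsilon$ fraction of the incident point–line pairs. Then $g$ agrees with a polynomial of total degree at most $2d$ on an $\Omega(\varepsilon^4)$ fraction of the plane.*

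*Proof.* Let $\nu$ be the number of agreeing lines through a random point. By convexity, $\mathbb E\,\nu(\nu-1)\ge\varepsilon^2s^2/2$. So some two directions agree with $g$ simultaneously on at least an $\varepsilon^2/2$ fraction of the plane. Take them as axes and apply Theorem 1 with $\varepsilon^2/4$ in place of $\varepsilon$. At least $\varepsilon^2p^2/4$ of these points are explained by a list of $O(\varepsilon^{-2})$ polynomials. ∎

## 5. Proof of Theorem 2

Take as columns $C_a(y)=\sum_iu_i(a)y^i$. Put $\alpha_0=(1+\eta)\sqrt\rho$. Call $(b,R)$ a *close pair* if $b\in\mathbb F$ and $R\in\mathbb F[x]$ has degree at most $d$ and agrees with $u^{(b)}$ on at least $\alpha_0n$ points.

**Interpolation.** We use Guruswami–Sudan interpolation over $\mathbb F[y]$, as in [BCIKS, BCHKS]. Set
$$\mu=\lceil1/\eta\rceil,\qquad W=\mu\alpha_0n,\qquad r=\lfloor W/d\rfloor,\qquad J=\lfloor er/\eta\rfloor.$$
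Then
$$1\le W\le\frac{4\sqrt\rho\,n}{\eta},\qquad r\le\frac4{\eta\sqrt\rho},\qquad J\le\frac{4e}{\eta^2\sqrt\rho},\qquad 2r(W+1)\le\frac{64n}{\eta^2}<p.$$

Consider the span of the monomials $x^iy^jz^l$ with $i+dl<W$ and $j\le J$. Its dimension is at least
$$(J+1)\frac{W^2}{2d}=(J+1)\frac{\mu^2(1+\eta)^2n}{2}.$$
For each $a\in X$, require that $Q(a+x',y,C_a(y)+z')$ have no term of total degree less than $\mu$ in $x',z'$. This imposes at most $n\frac{\mu(\mu+1)}2(J+er+1)$ linear conditions. Since $1/\mu\le\eta$ and $er/(J+1)<\eta$, there is a nonzero solution $Q$.

For a close pair $(b,R)$, the polynomial $Q(x,b,R(x))$ has degree less than $W$ and at least $W$ zeros counted with multiplicity. So $Q$ contains the row $(b,R)$.

**Proof of (a).** Let $Q_i$ be the distinct irreducible factors of $Q$ over $k$, with degrees $h_i$ in $y$ and $r_i$ in $z$. Let $Y_i$ be the set of $b$ for which $Q_i$ contains some close pair $(b,R)$. Put
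$$N_i=20r_ih_i+\frac{16(h_i+er_i)}{\eta\sqrt\rho}.$$
Declare $b$ exceptional if it lies in some $Y_i$ with $|Y_i|\le N_i$. The number of exceptional values is at most
$$20rJ+\frac{16(J+er)}{\eta\sqrt\rho}\le\frac{448e}{\rho\eta^3}.$$

Suppose that $|Y_i|>N_i$. Then $r_i\ge1$, since otherwise $|Y_i|\le h_i$. Choose finitely many close pairs contained in $Q_i$, say $N>N_i$ of them, with distinct values of $b$. Let $N'$ be the number of columns contained in $Q_i$. By Observation 4,
$$\alpha_0nN\le N'N+n(h_i+er_i).$$
Hence
$$N'>\alpha_0n-\frac{\eta\sqrt\rho\,n}{16}>\left(1+\frac\eta2\right)d.$$
Proposition 5 with $\theta=\eta/2$ shows that $Q_i$ is a multiple of $z-P_i$ for a $(d,e)$-polynomial $P_i$. There are at most $r$ such factors, and every close pair with nonexceptional $b$ is contained in one of them.

**Proof of (b).** By (a) and pigeonholing, there is one $P=P_i$ and there are $N>e/\zeta$ values of $b$ for which $P(x,b)$ agrees with $u^{(b)}$ on at least $\alpha n$ points. If $P$ contains $N'$ columns, then $\alpha nN\le N'N+ne$. So $N'\ge(\alpha-\zeta)n$. On these columns, $u_j(a)$ is the coefficient of $y^j$ in $P(a,y)$, for every $j$. ∎

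## 6. Sharpness

The map (1) also supplies the matching lower bound.

**Proposition 8.** *For all integers $d\ge1$ and $w\ge2$, and for infinitely many primes $p$, there are rows and columns of degree at most $d$ over $\mathbb F_p$, with $n=m=dw^6$, such that:*

- *the fraction of agreements is at least $\frac13w^{-3}=\frac13\sqrt{d/n}$;*
- *no $(d,d)$-polynomial contains more than $w^{-4}n$ rows.*

For large $w$, the conclusion of Theorem 1 therefore fails with $\varepsilon=w^{-3}/6$, that is, with $n=d/(36\varepsilon^2)$.

*Proof.* Write $[t]=\{1,\dots,t\}$.

*Degree one.* Take the $w^6$ points of $[w^2]^3$. Consider the planes $q\cdot V=q_0$, where $q\in[w]^3$ is primitive and $q_0\in[3w^3]$. At least half of the vectors in $[w]^3$ are primitive, so there are at least $w^6$ such planes. On average a plane contains $w^3/3$ of the points. Keep the $w^6$ richest planes.

Make a general rational affine change of coordinates and apply (1). We obtain rows with distinct values $b=v_2/v_1$ and columns with distinct values $a$. The fraction of agreements is at least $w^{-3}/3$.

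If $\gamma_0+\gamma_1x+\gamma_2y+\gamma_3xy$ contains the row of the point $v$, then
$$v_3=\gamma_0v_1+\gamma_2v_2,\qquad \gamma_1v_1+\gamma_3v_2=-1.$$
All such points are collinear. So, over any extension field, a $(1,1)$-polynomial contains at most $w^2$ rows.

*Degree $d$.* Let $\xi$ be transcendental over $\mathbb C$ and put $g(t)=t^d-\xi$. Over $\overline{\mathbb C(\xi)}$, use the grid $g^{-1}(X)\times g^{-1}(Y)$, with rows $R_{g(b')}(g(x))$ and columns $C_{g(a')}(g(y))$. The fraction of agreements is unchanged.

Suppose that a $(d,d)$-polynomial $P$ contains more than $dw^2$ rows. By interpolation, $P=P_0(y)+P_1(y)g(x)$, with coefficients in $\mathbb C(\xi)(g^{-1}(Y))$. Choose a fibre $g^{-1}(b)$ that includes a row of $P$.

The elements $\xi+b$, for $b\in Y$, are independent modulo $d$-th powers in $\mathbb C(\xi)^\times$. By Kummer theory, some automorphism over $\mathbb C(\xi)$ permutes the chosen fibre cyclically and fixes the other fibres pointwise. More than $d$ rows of $P$ lie outside the chosen fibre, so this automorphism fixes $P$. Hence $P$ contains every row of that fibre.

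Thus $P_0$ and $P_1$ are constant on $g^{-1}(b)$. Having degree at most $d$, they are affine functions of $g(y)$. So $P$ is a $(1,1)$-polynomial in $g(x)$ and $g(y)$, and it contains at most $dw^2$ rows. This is a contradiction.

*Prime fields.* The required properties are certified by finitely many ring identities. These are the agreements, the invertibility of differences of grid coordinates, and, for each set of $dw^2+1$ rows, a linear combination of the equations for $P$ that reads $0=1$. A finitely generated domain of characteristic zero has a homomorphism to $\mathbb F_p$ for infinitely many $p$ [VWW]. Applying such a homomorphism completes the proof. ∎

The last example shows that Theorem 1 needs a hypothesis on the characteristic, and that $p>d$ is not enough. I claim no novelty for the existence of a quadratic barrier over general fields; compare [LP].

**Example 9.** Let $q$ be an odd prime power, $X=Y=\mathbb F_{q^2}$ and $d=(q+1)/2$, so that $n=(2d-1)^2$. Put
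$$R_b(x)=(x+b^q)^d,\qquad C_a(y)=(y+a^q)^d.$$
With $t=a+b^q$, an agreement means $t^d=t^{qd}$. This holds exactly when $t$ is a square, so more than half of all pairs are agreements.

Suppose a $(d,d)$-polynomial $P$ contains row $b$. Comparing coefficients of $x^{d-1}$ gives $d\,b^q=P_{d-1}(b)$, where $\deg P_{d-1}\le d<q$ and $d\ne0$ in $\mathbb F_{q^2}$. So $P$ contains at most $q=\sqrt n$ rows.
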